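# Pointwise boundary values on affine fractals: Carleson and Fatou theorems

Claude

*Autonomous unpublished manuscript*

**Abstract.** Dutkay and Jorgensen showed that certain Cantor measures are boundaries of lacunary subspaces of the Hardy space, in a Hilbert space sense. We prove that they are boundaries pointwise. For every pair in their factorization of the Szegő kernel, the full sequence of Taylor partial sums converges almost everywhere with respect to the singular measure. Nontangential limits exist for all Cantor-type factors of Lebesgue measure, but can fail for general spectral pairs. To treat unbounded digit sets, we also prove Carleson's theorem on arbitrary, possibly unbounded, Vilenkin groups.

## 1. Introduction

Write $e(t)=e^{2\pi it}$ and $e_\gamma(x)=e(\gamma x)$. Suppose that $\Gamma\subset\mathbb N_0$ is a spectrum of a probability measure $\mu$, so that $(e_\gamma)_{\gamma\in\Gamma}$ is an orthonormal basis of $L^2(\mu)$. Put
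$$\mathcal Jf(z)=\sum_{\gamma\in\Gamma}\hat f(\gamma)z^\gamma,\qquad S_Nf=\sum_{\gamma\in\Gamma,\ \gamma<N}\hat f(\gamma)e_\gamma,\qquad S^*f=\sup_N|S_Nf|.$$

Dutkay and Jorgensen [DJ, Theorem 2.2 and Proposition 2.4] showed that $\mathcal J$ is an isometry onto a subspace $H^2(\Gamma)$ of $H^2$, and that $\mathcal Jf$ is the integral of $f$ against a Szegő-type kernel. From each nontrivial decomposition $A\oplus A'=\{0,\dots,R-1\}$ they constructed two singular spectral pairs whose kernels multiply to the Szegő kernel [DJ, Theorem 2.11]. Their results do not say whether $\mathcal Jf$ takes the boundary values $f$ pointwise. The classical theorems of Fatou and Carleson do not apply, because $\mu$ is singular.

### Previous results

* Gabardo and Lai [GL] classified the convolution factors of Lebesgue measure on $[0,1]$ and proved that they are spectral. Herr, Jorgensen and Weber [HJW] obtained $L^2(\mu)$ boundary representations for other kernels and for non-spectral measures.
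* Strichartz [S] proved almost everywhere convergence of the *lacunary* sums $S_{R^n}f$, $f\in L^1(\mu)$, for a class of Cantor measures. Tang and Wu [TW] settled the quarter Cantor measure, which he had left open.
* Ai, Jiang and Lei [AJL] extended this to further two-digit spectra and to Poisson means, which gives radial limits in those cases. These three papers rely on absolute bounds for the kernels.
* For other spectra, there are continuous functions with divergence at a point [DHS2], and $L^1$ functions with divergence on a set of positive measure [PA].
* Gosselin [Go] proved Carleson's theorem on bounded Vilenkin groups; see also [PSTW]. For unbounded groups it is a long-standing problem. Gát [Ga] obtained convergence there under a smoothness assumption.

I know of no earlier almost everywhere convergence theorem on $L^2(\mu)$ for the full sequence $S_Nf$, even for the quarter Cantor measure.

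### New results

A *tower* is a sequence of triples $(R_j,B_j,L_j)$, $j\ge0$, where $R_j\ge2$ is an integer, $B_j,L_j\subset\{0,\dots,R_j-1\}$ both contain $0$, and the matrix $(\#B_j)^{-1/2}(e(bl/R_j))_{b\in B_j,l\in L_j}$ is unitary. Put $Q_j=R_0\cdots R_{j-1}$. Let $\mu$ be the law of $x=\sum_jb_j/Q_{j+1}$, with independent uniform digits $b_j\in B_j$. Let $\Gamma$ be the set of finite sums $\sum_jl_jQ_j$ with $l_j\in L_j$. Define
$$t_k^*=\sum_{j<k}\frac{Q_j\max L_j}{Q_k}<1,\qquad y_k^*=\sum_{j\ge k}\frac{Q_k\max B_j}{Q_{j+1}}\le1,\qquad \kappa=\sup_kt_k^*y_k^*.$$

A *factor pair* is the pair $(\mu,\Gamma)$ of a tower
$$R_j=p_jq_j,\qquad B_j=q_j\{0,\dots,p_j-1\},\qquad L_j=\{0,\dots,p_j-1\},$$
where $p_j,q_j\ge2$, except that $p_0=1$ is allowed. By [GL], these measures are the factors in the factorizations of Lebesgue measure on $[0,1]$ in which neither factor is discrete. The quarter Cantor measure has $p_j=q_j=2$.

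**Theorem 1.** *Consider a tower with $\#B_j\le P$ for all $j$ and $\kappa<1/2$. Then $\Gamma$ is a spectrum of $\mu$. There are $C$ and $p_*>2$, depending only on $P$ and $\kappa$, such that*
$$\mu\{S^*f>\alpha\}\le C\alpha^{-p}\|f\|_p^p\qquad(\alpha>0,\ 2\le p\le p_*).$$
*Consequently, for every $f\in L^2(\mu)$, the Taylor series of $\mathcal Jf$ at $e(x)$ converges to $f(x)$ for $\mu$-almost every $x$. This applies to all factor pairs with bounded $p_j$, and in particular to all pairs constructed in [DJ, Theorem 2.11].*

A constant tower satisfies the hypothesis when $\max B\cdot\max L<(R-1)^2/2$. This includes $(R,\{0,R/2\},\{0,\tau\})$ for even $R$ and odd $0<\tau<R-1$, and hence, up to scaling, the nonnegative spectra of [AJL].

**Theorem 2.** *(a) On every group $\prod_{j\ge0}\mathbb Z_{p_j}$, with no restriction on the $p_j$, the maximal partial sum operator of the Vilenkin–Fourier series has weak type $(2,2)$ with an absolute constant. The series of every $L^2$ function therefore converges almost everywhere.*

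*(b) For a factor pair with arbitrary $p_j$ and $\sum_j1/q_j<\infty$, the operator $S^*$ has weak type $(2,2)$, and $S_Nf\to f$ almost everywhere for every $f\in L^2(\mu)$.*

**Theorem 3.** *For every factor pair and every $a\ge1$,*
$$\Big\|\sup_{0<|w|\le a\operatorname{Im}w}|\mathcal Jf(e(x+w))|\Big\|_{L^2(d\mu(x))}\le C_a\|f\|_2,$$
*where $C_a$ depends only on $a$. Hence $\mathcal Jf$ has nontangential limit $f(x)$ at $e(x)$ for $\mu$-almost every $x$.*

Some structural hypothesis is necessary for these pointwise statements.

**Theorem 4.** *The quarter Cantor measure has a spectrum $\Gamma\subset\mathbb N_0$ such that some $F\in H^2(\Gamma)$ is unbounded on the radius ending at $e(x)$, for $\mu$-almost every $x$.*

I do not obtain results below $L^2$, or strong type $(2,2)$ for $S^*$. Convergence of all partial sums is left open for factor pairs with unbounded $p_j$ and $\sum1/q_j=\infty$.

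The proof of Theorem 1 uses Fefferman's densities and his method of grouping tiles into trees [F]. Pointwise kernel bounds are replaced by a commutator estimate (Lemma 5) and a weighted energy inequality (Proposition 7). The proof of Theorem 2 uses selection by size, as in [C, H], and conditional variances along a tree, as in the tree martingales of Schipp and Weisz [SW]. Theorem 4 uses the tree structure of spectra from [DHS1].

## 2. Local estimates

In Sections 2–4, constants depend only on $P$ and $\kappa$ unless indicated otherwise.

We work in a finite model until the end of Section 4. Fix $n$, and use the trivial triple $(2,\{0\},\{0\})$ for all $j\ge n$ and all $j<0$. Keep $Q_0=1$ and $Q_{j+1}=R_jQ_j$. This does not increase $\kappa$. Now $\Gamma$ is finite and $\mu$ is uniform on a finite set $X$.

For $j\le k$, let $X_{j,k}$ and $\Gamma_{j,k}$ consist of the points and frequencies that use only digits with indices in $[j,k)$. The $e_\gamma$, $\gamma\in\Gamma_{j,k}$, form an orthonormal basis of $L^2(X_{j,k})$: to see orthogonality, average over $b_i$ at the lowest index $i$ where two frequencies differ. On $X_{j,k}$ put $y_j=Q_jx$, so that $0\le y_j\le1-Q_j/Q_k$. We also write $y_j$ for multiplication by this function.

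**Lemma 5.** *There is $\theta\in[3/4,1)$ with the following property. Let $j\le h\le k$. Let $Z$ be an operator on $L^2(X_{j,k})$ that is diagonal in the basis $(e_\gamma)$, with eigenvalues depending only on the digits $l_i$, $i\ge h$. Then $\|[Z,y_j]\|\le C\theta^{h-j}\|Z\|$.*

*Proof.* For an operator $Y$ on $L^2(X_{i,k})$, put $Y^t=e(ty_i)Ye(-ty_i)$. Let $t_0=t_i^*/2$ and $c=\cos\pi\kappa>0$. We claim that
$$\|Y^t-cY^{t_0}\|\le\sin(\pi\kappa)\|Y\|\qquad(0\le t\le t_i^*).\tag{1}$$
Contractions are convex combinations of unitaries, so we may assume that $U=Y^{t_0}$ is unitary. Then $Y^t=VUV^*$, where $V=e((t-t_0)(y_i-y_i^*/2))$. The eigenvalues of $V$ have arguments in $[-\pi\kappa/2,\pi\kappa/2]$. Thus each of $V^*$ and $U^*VU$ moves unit vectors by an angle at most $\pi\kappa/2$, angles being measured by $\arccos\operatorname{Re}\langle\cdot,\cdot\rangle$. For a unit vector $v$ we get $\operatorname{Re}\langle U^*VUV^*v,v\rangle\ge c$. Hence $\|(U^*VUV^*-c)v\|^2\le1-c^2$, which proves (1).

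For $i\le h$, let $Z_i$ be the operator on $L^2(X_{i,k})$ with the same eigenvalue function as $Z$. Fix $s\ge1$, and write $L^2(X_{i-s,k})=L^2(X_{i-s,i})\otimes L^2(X_{i,k})$. In this decomposition,
$$e_{\alpha+\eta}=e_\alpha\otimes e(\alpha y_i/Q_i)e_\eta\qquad(\alpha\in\Gamma_{i-s,i},\ \eta\in\Gamma_{i,k}).$$
Therefore $Z_{i-s}=\Phi(Z_i)$, where $\Phi(Y)=\sum_\alpha\pi_\alpha\otimes Y^{\alpha/Q_i}$ and $\pi_\alpha$ is the projection onto $e_\alpha$.

Define $|Z|_i=\inf\{\|Y\|+20\|[H,y_i]\|:Z=Y+H\}$. Since $\|y_i-\frac12\|\le\frac12$, we have $\|[Z,y_i]\|\le|Z|_i\le\|Z\|$. Also
$$\|[1\otimes H,y_{i-s}]\|\le2^{-s}\|[H,y_i]\|,\qquad \|H^t-H\|\le2\pi|t|\,\|[H,y_i]\|.$$
Compare $\Phi(Y)$ with $1\otimes cY^{t_0}$, using (1), and compare $\Phi(H)$ with $1\otimes H$. This gives
$$|\Phi(Y+H)|_{i-s}\le(\sin\pi\kappa+20\cdot2^{-s})\|Y\|+(2\pi+20\cdot2^{-s})\|[H,y_i]\|.$$
For a large fixed $s$, the map $\Phi$ thus contracts these seminorms by a fixed factor less than $1$. Iterate it $\lfloor(h-j)/s\rfloor$ times, ending at level $j$. ∎

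A *$j$-cylinder* is a subset of $X$ with prescribed digits $b_i$, $i<j$. Let $E_j$ denote averaging over $j$-cylinders. A *$j$-cell* is a subset of $\Gamma$ with prescribed digits $l_i$, $i\ge j$, and a *$j$-set* is a union of $j$-cells. Cylinders and cells carry their level $j$ as a label. The $(j+1)$-cell containing a $j$-cell $\omega$ is its *parent* $\hat\omega$, and $\omega$ is a *child* of $\hat\omega$. Let $\omega_j(\xi)$ be the $j$-cell containing $\xi$, and put
$$\sigma_j(\xi)=\omega_{j+1}(\xi)\setminus\omega_j(\xi).$$

Fix $f$, and put $f_U=\sum_{\gamma\in U}\hat f(\gamma)e_\gamma$. This is an entire function. For a $j$-cylinder $I$ and a $j$-cell $\omega$, let $x_I=\min I$ and
$$a_{I,\omega}(w)=(e_{-\min\omega}f_\omega)(x_I+w/Q_j).$$
For $a(w)=\sum_ra_rw^r$, let $\|a\|_\circ^2=\sum_r4^r|a_r|^2$. This is the mean of $|a|^2$ over $|w|=2$. The *local mass* of a $j$-set $U$ is the function
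$$m_j(U)=\sum_{j\text{-cells }\omega\subset U}\|a_{I,\omega}\|_\circ^2\quad\text{on each $j$-cylinder }I.$$

**Lemma 6.** *Let $j\le k$, and let $U,U'$ be $j$-sets.*

*(a) $E_j|f_U|^2\le Cm_j(U)$.*

*(b) If some $k$-set contains $U$ and misses $U'$, then*
$$|E_j(f_U\overline{f_{U'}})|\le C\theta^{k-j}\sqrt{m_j(U)m_j(U')}.$$
*If $U$ misses $\omega_k(\xi)$, then $|E_j(e_{-\xi}f_U)|\le C\theta^{k-j}\sqrt{m_j(U)}$.*

*(c) If $U$ is a $k$-set, then both $\sum_{k\text{-cells }\omega\subset U}E_j|f_\omega|^2$ and $E_jm_k(U)$ are at most*
$$CE_j|f_U|^2+C\theta^{k-j}m_j(U).$$
*In particular, $m_{j+1}(U)\le Cm_j(U)$ pointwise for every $(j+1)$-set $U$.*

*(d) If $U\subset\omega_{j+d}(\xi)$ with $d\ge0$, then $|f_U|\le C_d\sqrt{m_j(U)}$. The oscillation of $e_{-\xi}f_U$ on an $i$-cylinder, $i\ge j$, is at most $C_d2^{j-i}\sqrt{m_j(U)}$.*

*(e) For every $\xi\in\Gamma$,*
$$m_j(\omega_j(\xi))\le C|f_{\omega_j(\xi)}|^2+C\sum_{i<j}2^{i-j}m_i(\sigma_i(\xi)).$$

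*Proof.* Fix a $j$-cylinder $I$, and identify it with $X_{j,k'}$ for large $k'$. Since $x_I\min\omega\in\mathbb Z$ for every $j$-cell $\omega$, on $I$ we have
$$f_U=\sum_{r\ge0}y_j^ru_r,\qquad u_r=\sum_{\omega\subset U}(a_{I,\omega})_r\,e_{\min\omega},\qquad \|u_r\|\le2^{-r}\sqrt{m_j(U)}.$$
This proves (a).

For (b), let $\Pi$ be the diagonal projection onto the frequencies in the separating $k$-set. Then $\Pi u_r=u_r$. By Lemma 5 and the bound $\|[\Pi,y_j^r]\|\le r\|[\Pi,y_j]\|$,
$$\|(1-\Pi)f_U\|\le C\theta^{k-j}\sqrt{m_j(U)}.$$
Likewise $\|\Pi f_{U'}\|\le C\theta^{k-j}\sqrt{m_j(U')}$. With (a), this gives the first assertion. The argument also applies when the second function is $e_\xi$, whose local mass is at most $C$. This gives the second assertion.

For (c), assign the $k$-cells of $U$ independently at random to two sets $U^+$ and $U^-$. Then $\sum_\omega|f_\omega|^2$ is the expectation of
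$$|f_{U^+}-f_{U^-}|^2=|f_U|^2-4\operatorname{Re}f_{U^+}\overline{f_{U^-}}.$$
So (b) gives the first bound. It now suffices to prove the second bound for a single $k$-cell $\omega$, with $k>j$.

Identify the $k$-cylinders $I'\subset I$ with the points of $X_{j,k}$. Regard $\mathbf a(w)=(a_{I',\omega}(w))_{I'}$ as an element of $L^2(X_{j,k})$. Put $\varrho=Q_j/Q_k\le2^{j-k}$, and define $\Theta e_\beta=(\beta/Q_k)e_\beta$ for $\beta\in\Gamma_{j,k}$. Splitting $\omega$ into $j$-cells gives
$$\mathbf a(w)=\sum_{r\ge0}(y_j+\varrho w)^re(w\Theta)v_r,\qquad v_r=\sum_\beta(a_{I,\omega_j(\min\omega+\beta)})_r\,e_\beta,$$
and $\|v_r\|\le2^{-r}\sqrt{m_j(\omega)}$.

Apply Lemma 5 to each digit of $\beta/Q_k$. We obtain
$$\|[\Theta,y_j]\|\le C\sum_{j\le h<k}2^{h-k}\theta^{h-j}\le C\theta^{k-j}.$$
For $|w|\le2$ we have $|y_j+\varrho w|\le3/2$. Replacing $y_j+\varrho w$ by $y_j$, and then commuting, gives
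$$\|\mathbf a(w)-e(w\Theta)\mathbf a(0)\|\le C\theta^{k-j}\sqrt{m_j(\omega)}\qquad(|w|\le2).$$
Now $E_j|f_\omega|^2$ is an average of $\|\mathbf a(w)\|^2$ over points $w\in[0,1]$, where $e(w\Theta)$ is unitary. And $E_jm_k(\omega)$ is its average over $|w|=2$, where $\|e(w\Theta)\|\le e^{4\pi}$. The second bound follows. The pointwise assertion follows from (a) and $m_{j+1}\le PE_jm_{j+1}$.

For (d), take $k=j+d$ and apply the pointwise assertion $d$ times, with $f_U$ in place of $f$. For a $k$-cylinder $I'$, the function $w\mapsto(e_{-\xi}f_U)(x_{I'}+w/Q_k)$ then has $\|\cdot\|_\circ$-norm at most $C_d\sqrt{m_j(U)}$. Here we used $0\le\xi-\min\omega_k(\xi)<Q_k$. This function and its derivative are therefore bounded by $C_d\sqrt{m_j(U)}$ on $|w|\le3/2$, which proves (d).

For (e), write $e_{-\xi}f_{\omega_j(\xi)}=\hat f(\xi)+\sum_{i<j}F_i$, where $F_i=e_{-\xi}f_{\sigma_i(\xi)}$. For $x\in I$, the preceding paragraph with $d=1$ gives
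$$\|F_i(x_I+\cdot/Q_j)-F_i(x)\|_\circ\le C2^{i-j}\sqrt{m_i(\sigma_i(\xi))}.$$
Indeed, use the norm bound when $i=j-1$ and the derivative bound when $i\le j-2$. Sum over $i$ and apply Cauchy–Schwarz. ∎

## 3. A weighted energy inequality

A *tile* of level $j\in[0,n]$ is a product $I\times\omega$ of a $j$-cylinder and a $j$-cell. If two tiles meet, the one of lower level has the larger cylinder and the smaller cell. Call a member of a family of tiles *initial* if it meets no member of lower level. Initial members are pairwise disjoint. Every member meets an initial member of level at most its own.

Fix $G\subset X$ and a function $\lambda:X\to\Gamma$. The *density* of a tile is
$$\delta(I,\omega)=\mu\{x\in I\cap G:\lambda(x)\in\omega\}/\mu(I).$$
For integers $u\ge0$, let $\mathcal T_u$ be the set of initial members of the family of tiles with $\delta\ge2^{-u}$. By disjointness, $\sum_{T\in\mathcal T_u}\mu(I_T)\le2^u\mu(G)$.

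For such a tile $T=I_T\times\omega_T$, of level $j_T$, choose $\xi_T\in\omega_T$. Let $r_j(x,T)$ be the least $r\ge0$ such that $j_T-r\le j$ and $x$ lies in the $(j_T-r)$-cylinder containing $I_T$. Put $A=2P$, and define measures on $\Gamma$ by
$$W_j(x;U)=\sum_{u\ge0}\sum_{T\in\mathcal T_u}4^{-u}A^{-r_j(x,T)}1_U(\xi_T)\qquad(j\in\mathbb Z).$$
We usually omit $x$. The measure $W_j$ is constant on $j$-cylinders, equals $W_n$ for $j\ge n$, and tends to $0$ as $j\to-\infty$. Moreover,
$$W_j\le W_{j+1}\le AW_j,\qquad \delta(I,\omega)^2\le4W_j(\omega)\ \text{ on }I,\qquad \int W_n(\Gamma)\,d\mu\le4\mu(G),\tag{2}$$
where $I\times\omega$ is any tile of level $j$. The first property follows from $r_{j+1}\le r_j\le r_{j+1}+1$. For the second, choose $u$ with $2^{-u}\le\delta<2^{1-u}$ and use an initial tile meeting $I\times\omega$. For the third, use $\int A^{-r_n(x,T)}d\mu\le\sum_r(P/A)^r\mu(I_T)=2\mu(I_T)$.

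For $s\in\mathbb Z$ and $r\ge1$, define the $x$-dependent sets
$$V^s_{j,k}=\{\gamma:W_j(\omega_k(\gamma))>2^s\},\qquad D_j^{s,r}=V^s_{j,j+r+1}\setminus V^s_{j-1,j+r}.$$
The sets $V^s_{j,k}$ increase in both $j$ and $k$. A $(j+r)$-cell $\omega$ lies in $D_j^{s,r}$ exactly when $W_{j-1}(\omega)\le2^s<W_j(\hat\omega)$.

Choose $\varepsilon$ with $A^{3\varepsilon}=\theta^{-1/4}$. Then $0<\varepsilon<1/4$ and $A^{2\varepsilon}<3/2$. Put $g(t)=\min(t,1/t)^\varepsilon$, with $g(0)=0$, and
$$M_r(s)=\sum_j\int m_j(D_j^{s,r})\,d\mu,\qquad \mathcal M_r=\sum_sg(2^s)M_r(s),\qquad \mathcal N=\int|f|^2\min(1,W_n(\Gamma))^\varepsilon d\mu.$$

**Proposition 7.** *There is an integer $K=K(P,\kappa)\ge1$ such that $\sum_{r\ge K}\theta^{r/2}\mathcal M_r\le\mathcal N$.*

*Proof.* For fixed $x,s,r$, the sets $D_j^{s,r}$ are disjoint, so at most $\#\Gamma$ of them are nonempty. In the finite model, $m_j(\Gamma)$ is bounded uniformly in $j$ and $x$. Thus $\sup_r\mathcal M_r<\infty$, and $\Sigma_r=\sum_{r'\ge r}\theta^{r'/2}\mathcal M_{r'}$ is finite.

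For a $(j+r)$-cell $\omega$, put
$$\beta_j^r(\omega)=\sum\{g(2^s):W_{j-1}(\omega)\le2^s<W_j(\hat\omega)\}.$$
Then $\mathcal M_r=\sum_{j,\omega}\int\beta_j^r(\omega)m_j(\omega)$. Define also $\mathcal P_r=\sum_{j,\omega}\int\beta_j^r(\omega)|f_\omega|^2$.

**Step 1: $\mathcal P_r\le C(\mathcal N+\Sigma_r)$.** Fix $s$, and write $D_j=D_j^{s,r}$ and $Y_j=\Gamma\setminus V^s_{j,j+r+1}$. Since $Y_{j-1}=Y_j\sqcup D_j$, telescoping gives
$$\sum_j|f_{D_j}|^2=|f|^21_{\{W_n(\Gamma)>2^s\}}-2\operatorname{Re}\sum_jf_{D_j}\overline{f_{Y_j}}.$$
If $D_j\ne\emptyset$, then $Y_j$ is the disjoint union of the sets $V^s_{j,j+r'+1}\setminus V^s_{j,j+r'}$ over $r'>r$. Such a set lies in $D_j^{s,r'}$, and the $(j+r')$-set $V^s_{j,j+r'}$ separates it from $D_j$. All these sets are constant on $j$-cylinders. Lemma 6(b) gives
$$|E_j(f_{D_j}\overline{f_{Y_j}})|\le C\sum_{r'>r}\theta^{r'}\sqrt{m_j(D_j)m_j(D_j^{s,r'})}\le C\sum_{r'\ge r}\theta^{r'}m_j(D_j^{s,r'}).$$
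Split $D_j$ into $(j+r)$-cells using Lemma 6(c). Integrate, multiply by $g(2^s)$, and sum over $s$. This proves the claim.

**Step 2: $\mathcal M_r\le C\mathcal P_r+Cr^2A^{3\varepsilon r}(\mathcal P_{2r}+\theta^r\mathcal M_{2r})$.** For a $k$-cell $\omega$, put
$$h(\omega)=\beta^{2r}_{k-2r}(\omega),\qquad w(\omega)=W_{k-2r}(\hat\omega).$$
Both are constant on $(k-2r)$-cylinders. Lemma 6(c) therefore gives
$$\mathcal I:=\sum_k\sum_{k\text{-cells }\omega}\ \sum_{i=k-r}^k\int h(\omega)m_i(\omega)\le Cr(\mathcal P_{2r}+\theta^r\mathcal M_{2r}).\tag{3}$$

Call $\omega$ *light* at $x$ if $W_{k-2r}(\omega)\le w(\omega)/2$, and *heavy* otherwise. For $w>0$, the interval $[w/2,w)$ contains a power of $2$. Hence light cells satisfy
$$h(\omega)\ge\tfrac12g(w(\omega)).\tag{4}$$

Let $j=k-r$ and $w=w(\omega)$. By (2), the powers of $2$ counted in $\beta_j^r(\omega)$ lie in $[W_{k-2r}(\omega),A^rw)$. Those below $w$ are also counted in $h(\omega)$. Those in $[w/2,A^rw)$ contribute at most $CrA^{\varepsilon r}g(w)$. Thus
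$$\beta_j^r(\omega)\le CrA^{\varepsilon r}h(\omega)\ \text{ if $\omega$ is light},\qquad \beta_j^r(\omega)\le CrA^{\varepsilon r}g(w)\ \text{ if $\omega$ is heavy}.\tag{5}$$
So light cells contribute at most $CrA^{\varepsilon r}\mathcal I$ to $\mathcal M_r$.

For a heavy cell, form a chain $\omega=\omega_k\supset\omega_{k-1}\supset\cdots$, where $\omega_i$ is the first child of $\omega_{i+1}$ that maximizes $W_{i-2r}$. The chain is constant on $j$-cylinders. Put $\sigma_i=\omega_{i+1}\setminus\omega_i$. Every $i$-cell $\omega'\subset\sigma_i$ is light. By (2) and the choice of the chain, $A^{-2(k-i)}w\le w(\omega')\le w$. Now (4) and (5) give
$$\beta_j^r(\omega)\le CrA^{\varepsilon r}A^{2\varepsilon(k-i)}h(\omega').\tag{6}$$

Average Lemma 6(e) over the $j$-cylinder, and apply Lemma 6(a) to $\omega\setminus\omega_j$. We obtain
$$m_j(\omega)\le CE_j|f_\omega|^2+C\sum_{j\le i<k}m_j(\sigma_i)+C\sum_{i<j}2^{i-j}m_i(\sigma_i).$$
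Multiply by $\beta_j^r(\omega)$, sum over $j$ and heavy $\omega$, and integrate. The first term contributes at most $C\mathcal P_r$. For fixed $i$ and $j$, the sets $\sigma_i$ belonging to different $\omega$ are disjoint. By (6) and $A^{2\varepsilon}<3/2$, each of the other two terms contributes at most $CrA^{3\varepsilon r}\mathcal I$. With (3), this proves the claim.

**Step 3.** Steps 1 and 2 give $\mathcal M_r\le Cr^2\theta^{-r/4}(\mathcal N+\Sigma_r)$. Hence
$$\Sigma_K\le C\Big(\sum_{r\ge K}r^2\theta^{r/4}\Big)(\mathcal N+\Sigma_K).$$
Choose $K$ so that the coefficient is at most $1/2$. ∎

## 4. Proof of Theorem 1

For $\xi\in\Gamma$, put $u_k^\xi=f_{\sigma_k(\xi)\cap[0,\xi)}$. Frequencies are ordered by their highest differing digit. So $u_k^\xi$ is a sum over whole $k$-cells, it depends on $\xi$ only through $\omega_k(\xi)$, and $S_\xi f=\sum_{0\le k<n}u_k^\xi$.

For $x\in G$ and $0\le k<n$, put $w_k(x)=W_{k-K}(x;\omega_{k+1}(\lambda(x)))$. By (2), these numbers are positive and nondecreasing in $k$. Define
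$$S^{(s)}(x)=\sum_{k:\ 2^s<w_k(x)\le2^{s+1}}u_k^{\lambda(x)}(x).$$
We shall prove
$$\|1_GS^{(s)}\|_2\le C2^{s/4}\sum_{r\ge K}\theta^r\sqrt{M_r(s)}.\tag{7}$$

**Trees.** Fix $s$. A *node* at time $j<n-K$ is a pair $(I,\omega)$, consisting of a $j$-cylinder and a $(j+K+1)$-cell, such that $2^s<W_j(\omega)\le2^{s+1}$ on $I$.

At most one child $\omega'$ of $\omega$ satisfies $W_{j-1}(\omega')>2^s$. If there is one, it forms a node with the $(j-1)$-cylinder containing $I$, called the *predecessor*. All other children lie in $D_j^{s,K}$. Since $W_j\to0$ as $j\to-\infty$, following predecessors leads to a node without one, the *root*. A *tree* is the set of nodes with a given root.

Consider a tree $T$ with root $(I_0,\omega^0)$ at time $j_0$, and choose $\xi\in\omega^0$. On $I_0$, let $\tau$ be the first $j>j_0$ such that $W_j(\omega_{j+K+1}(\xi))>2^{s+1}$ or $j=n-K$. This is a stopping time. The nodes of $T$ over $x$ have cells $\omega_{j+K+1}(\xi)$, for $j_0\le j<\tau(x)$. For $j>j_0$, let $\chi_j$ be the indicator of $I_0\cap\{j<\tau\}$. Put
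$$H_T^2=1_{I_0}m_{j_0}(\omega^0)+\sum_{j>j_0}\chi_jm_j(\sigma_{j+K}(\xi)).$$
The sets appearing here consist of the children that are not predecessors. Therefore
$$\sum_T\|H_T\|_2^2\le M_K(s).\tag{8}$$

We need a similar fact for wider cells.

$(*)$ *Let $j_0\le i<j$, let $r=j+K-i$, and let $I$ be an $i$-cylinder meeting $\{\chi_j=1\}$. Then $\sigma_{j+K}(\xi)\subset D_i^{s,r}$ on $I$. For fixed $i,j,I$, these sets are disjoint for different trees.*

Indeed, on $I$ we have $W_i(\omega_{i+K+1}(\xi))>2^s$ and $W_i(\omega_{j+K+1}(\xi))\le2^{s+1}$. Thus $W_i(\sigma_{j+K}(\xi))<2^s$, which gives the inclusion. Also $\omega_{j+K+1}(\xi)$ contains the cell of only one node over $I$ at time $i$, so it determines the tree.

**The tree estimate.** For each tree and each $j>j_0$, fix a $(j+K)$-set $U_j\subset\sigma_{j+K}(\xi)$. Put
$$F_j=e_{-\xi}f_{U_j},\qquad Z_T=\sup_N\Big|\sum_{j_0<j\le N}\chi_jF_j\Big|.$$
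We claim that
$$\Big(\sum_T\|Z_T\|_2^2\Big)^{1/2}\le C\sum_{r\ge K}\theta^r\sqrt{M_r(s)}.\tag{9}$$

Write $\Delta_i=E_i-E_{i-1}$, so that $F_j=E_{j_0}F_j+\sum_{i>j_0}\Delta_iF_j$. For $d\in\mathbb Z$, let $\chi_{j,d}$ be the indicator of the union of the $(j+d-1)$-cylinders meeting $\{\chi_j=1\}$. For fixed $d$, the functions
$$\chi_{j,d}\Delta_{j+d}F_j,\qquad \min(j,j+d)>j_0,$$
are martingale differences. Let $Z_{T,d}$ be the maximal function of their sums. The cutoff $\chi_j$ only truncates the sum defining $Z_T$, and $\chi_{j,d}=1$ wherever $\chi_j=1$. Hence
$$Z_T\le\sum_{j>j_0}\chi_j|E_{j_0}F_j|+\sum_dZ_{T,d}.$$

For $d\ge1$ we have $\chi_{j,d}=\chi_j$. Lemma 6(d), Doob's inequality and (8) give $\sum_T\|Z_{T,d}\|_2^2\le C4^{-d}M_K(s)$.

For $d\le0$, put $i=j+d-1$ and $r=j+K-i=K+1-d$. Lemma 6(b) and (c) give
$$|E_iF_j|+|E_{i+1}F_j|\le C\theta^r\sqrt{m_i(\sigma_{j+K}(\xi))}.$$
By Doob's inequality and $(*)$, $\sum_T\|Z_{T,d}\|_2^2\le C\theta^{2r}M_r(s)$.

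Taking $i=j_0$ in the same way gives $\sum_T\|\chi_jE_{j_0}F_j\|_2^2\le C\theta^{2r}M_r(s)$, where $j=j_0+r-K$ in each tree. Minkowski's inequality now proves (9).

**The gain from density.** For $x\in G$, the indices $k=j+K$ occurring in $S^{(s)}(x)$ correspond to consecutive nodes over $x$, at times $j_1\le j\le j_2$. Each is the predecessor of the next, so they belong to one tree. Let $G_T$ be the set of $x\in G$ for which this tree is $T$.

For $j>j_1$, we have $u^{\lambda(x)}_{j+K}=u^\xi_{j+K}$. The term with $j=j_1$ is a sum over some children of $\omega_{j_1+K+1}(\xi)$. By Lemma 6(d), those that are not predecessors contribute at most $CH_T$. The predecessor, if there is one, has
$$f_{\omega_{j_1+K}(\xi)}=f_{\omega^0}+\sum_{j_0<j<j_1}f_{\sigma_{j+K}(\xi)}.$$
It follows that
$$|S^{(s)}|\le C(H_T+Z_T+Z_T')\quad\text{on }G_T,$$
where $Z_T$ is formed with $U_j=\sigma_{j+K}(\xi)$ and $Z_T'$ with $U_j=\sigma_{j+K}(\xi)\cap[0,\xi)$.

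Partition $I_0$ into the cylinders $I$ of level $\tau$. On each of them $H_T$ is constant, and $Z_T,Z_T'$ oscillate by at most $CH_T$, by Lemma 6(d). If $x\in G_T\cap I$, then $1\le\tau+K\le n$ and $\lambda(x)\in\omega_{\tau+K}(\xi)$. On $I$,
$$W_{\tau+K}(\omega_{\tau+K}(\xi))\le A^{K+1}W_{\tau-1}(\omega_{\tau+K}(\xi))\le C2^s.$$
Apply the density bound in (2) to each $(\tau+K)$-cylinder in $I$. This gives $\mu(G_T\cap I)\le C2^{s/2}\mu(I)$. Therefore
$$\int_{G_T}|S^{(s)}|^2\le C2^{s/2}\int(H_T^2+Z_T^2+Z_T'^2).$$
Summing over $T$ and using (8) and (9) proves (7).

**The maximal inequality.** Let $G'=G\cap\{W_n(\Gamma)\le8\}$. By (2), $\mu(G')\ge\mu(G)/2$. Only values $s\le2$ occur on $G'$. Proposition 7 gives $M_r(s)\le2^{\varepsilon|s|}\theta^{-r/2}\mathcal N$ for $r\ge K$. Summing (7) over $s\le2$ yields
$$\int_{G'}|S_{\lambda(x)}f(x)|^2d\mu(x)\le C\mathcal N.$$
For $2\le p\le p_*:=2/(1-\varepsilon)$, Hölder's inequality and (2) give $\mathcal N\le C\|f\|_p^2\mu(G)^{1-2/p}$.

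Choose $\lambda(x)$ to maximize $|S_\lambda f(x)|$, and let $G$ be the set where this maximum exceeds $\alpha$. We obtain $\mu(G)\le C\alpha^{-p}\|f\|_p^p$. The only remaining partial sum is $f$ itself. This proves the maximal inequality in the finite model, uniformly in $n$.

**Passage to the limit.** The measures $\mu_n$ of the finite models converge weakly to $\mu$. For continuous $f$ and fixed $N$, the sums $S_Nf$ formed with $\mu_n$ converge uniformly to those formed with $\mu$. So orthonormality and the inequality for $\max_{N\le N_0}|S_Nf|$ pass to $\mu$. Use the density of continuous functions, and let $N_0\to\infty$.

Since $S_{Q_k}1=1$, Lemma 5 gives $\|x^m-S_{Q_k}x^m\|_2\le Cm\theta^k$ in every model with $n\ge k$, and hence for $\mu$. Thus $\Gamma$ is a spectrum. Almost everywhere convergence follows from the maximal inequality and the density of finite exponential sums.

**The examples.** A factor pair with $p_j\le P$ has $t_k^*<1/q_{k-1}\le1/2$ for $k\ge1$, and
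$$y_k^*\le1-\frac1{p_k}+\frac1{p_kq_k}\le1-\frac1{2P}.$$
So $\kappa<1/2$.

Unwinding the induction in the proof of [DJ, Theorem 2.11] gives a factorization $R=n_1\cdots n_r$ and a nonempty proper subset $\mathcal S\subset\{1,\dots,r\}$. The spatial and frequency digit sets are then
$$\sum_{i\in\mathcal S}n_{i+1}\cdots n_r\{0,\dots,n_i-1\}\quad\text{and}\quad\sum_{i\in\mathcal S}n_1\cdots n_{i-1}\{0,\dots,n_i-1\}.$$
Extend $(n_i)$ and $\mathcal S$ periodically. Let $p_j$ and $q_j$ be the products of the $n_i$ over the successive runs inside and outside $\mathcal S$, with $p_0=1$ if $1\notin\mathcal S$. This exhibits the pair as a factor pair with $p_j\le R$. ∎

## 5. Proof of Theorem 2

Constants in this section are absolute. We use the following known discrete form of the Carleson–Hunt theorem; compare [Ga].

**Lemma 8.** *For $d(b)=\sum_{0\le l<p}v_le(lb/p)$ on $\mathbb Z_p$, put $d_*(b)=\max_r|\sum_{l\le r}v_le(lb/p)|$. Then $\|d_*\|_u\le C\|d\|_u$ for $u=2,4$, uniformly in $p$.*

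*Proof.* Use normalized measures. Let $D(t)=\sum_lv_le(lt)$, and let $D^*$ be its maximal partial sum. The Carleson–Hunt theorem [C, H] gives $\|D^*\|_u\le C\|D\|_u$. The Marcinkiewicz–Zygmund inequality [Z, Chapter X, §7] gives $\|D\|_u\le C\|d\|_u$.

All partial sums of $D$ are reproduced by a de la Vallée Poussin kernel bounded by $\phi(t)=Cp(1+p\operatorname{dist}(t,\mathbb Z))^{-2}$. Thus $d_*(b)^u\le C((D^*)^u*\phi)(b/p)$. Average over $b$, using $p^{-1}\sum_b\phi(b/p-t)\le C$. ∎

For (a), it suffices to treat a finite product $\prod_{j<n}\mathbb Z_{p_j}$, with Haar measure $\mu$. Its characters $\chi_\gamma(b)=\prod_je(l_jb_j/p_j)$ are ordered by the highest differing digit. Define cylinders, cells, tiles, $f_\omega$ and $u_k^\xi$ as before, with $\chi_\gamma$ in place of $e_\gamma$.

Put $z(\omega)=|f_\omega|^2$. For a $(k+1)$-cell $\omega$ with children $\omega^0,\omega^1,\dots$ in order, define
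$$\rho(\omega)=\sum_lz(\omega^l)=E_kz(\omega),\qquad c(\omega)=\max_r\Big|\sum_{l\le r}f_{\omega^l}\Big|,$$
$$V(\omega)=\max_l\big(V(\omega^l)+\rho(\omega)-z(\omega^l)\big).$$
For $0$-cells, put $\rho=V=z$ and $c=\sqrt z$. For a $(k+1)$-cell, $z$ and $c$ are constant on $(k+1)$-cylinders, while $\rho$ and $V$ are constant on $k$-cylinders.

The *size* of a tile is $\max(2\sqrt\rho,\,c,\,\sqrt{V/2})$. Let $\mathcal A_\sigma$ be the set of initial members of the family of tiles of size greater than $\sigma$.

**Step 1: counting.** We claim that
$$\sum_{T\in\mathcal A_\sigma}\mu(I_T)\le C\sigma^{-2}\|f\|_2^2.\tag{10}$$
By homogeneity, take $\sigma=1$. Let $\psi(t)=t_+^2$ for $t\le1$, and $\psi(t)=2t-1$ for $t\ge1$. For a $(k+1)$-cell, put
$$\mathcal G(\omega)=E_k\psi(z(\omega))-\sum_l\psi(z(\omega^l)).$$
Convexity and superadditivity of $\psi$ on $[0,\infty)$ give $\mathcal G\ge0$. Telescoping gives $\sum_{k,\omega}\int\mathcal G(\omega)\le2\|f\|_2^2$.

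Suppose that $\rho=\rho(\omega)\le1/4$ on a $k$-cylinder. Choose there a child $\omega^{l_0}$ with the largest $z$, and let $d=f_\omega-f_{\omega^{l_0}}$. Write $z=z(\omega)$. We have
$$\psi(z)-\psi(\rho)-\psi'(\rho)(z-\rho)\ge\tfrac34\min(|z-\rho|^2,|z-\rho|),$$
and $\rho^2-\sum_lz(\omega^l)^2\ge\rho(\rho-z(\omega^{l_0}))=\rho E_k|d|^2$. Therefore
$$\mathcal G(\omega)\ge\tfrac34E_k\min(|z-\rho|^2,|z-\rho|)+\rho E_k|d|^2.\tag{11}$$
Where $|d|\le3\sqrt\rho$, we have $|d|^4\le9\rho|d|^2$. Elsewhere $z-\rho\ge|d|^2/3$. So (11) implies
$$E_k\min(|d|^4,|d|^2)\le C\mathcal G(\omega).\tag{12}$$

Every tile of $\mathcal A_1$ is of at least one of the following three types.

*(i) $\rho>1/4$.* At level $k+1$, whether $I\times\omega$ is an initial tile of this type depends only on $\omega$ and the $k$-cylinder containing $I$. At level $0$ we have $\rho=z$. Summing over these tiles gives
$$\sum\mu(I)\le4\sum\int_I\rho(\omega)=4\sum\int_Iz(\omega)\le4\|f\|_2^2.$$
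The last step is Bessel's inequality. Indeed, for disjoint tiles the functions $\mu(I)^{-1/2}1_I\chi_{\min\omega}$ are orthonormal, and the squared moduli of the corresponding coefficients of $f$ are $\int_Iz(\omega)$.

*(ii) $\rho\le1/4$ and $c>1$.* On the $k$-cylinder, $d$ is a function of $b_k$ times a character in the later digits. Since $c\le1/2+d_*$, we have $d_*>1/2$. Split $d$ at height $1$, and apply Lemma 8 with $u=4$ to the small part and $u=2$ to the large part. By (12), the conditional probability of $d_*>1/2$ is at most $C\mathcal G(\omega)$. These tiles therefore contribute at most $C\|f\|_2^2$.

*(iii) $\rho\le1/4$, $c\le1$ and $V>2$.* Then $Y:=V-z>1$. Call a tile *alive* if $\rho\le1/4$ and it meets no lower-level tile of size greater than $1$. At level $k+1$, this condition is determined by the $k$-cylinder. It implies that the corresponding child tiles are alive and have size at most $1$.

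We have $Y(\omega)=\max_lY(\omega^l)+\rho-z$ and $E_k(\rho-z)=0$. Also $\psi(t+h)\le\psi(t)+\psi'(t)h+2\min(h^2,|h|)$. On alive tiles, (11) therefore gives
$$E_k\psi(Y(\omega))\le\sum_l\psi(Y(\omega^l))+C\mathcal G(\omega).$$
Let $\Lambda_k$ be the sum of $\int_I\psi(Y(\omega))$ over the alive tiles of level $k$. Let $\Lambda_k'$ be the part coming from tiles of size greater than $1$. Then $\Lambda_0=0$ and
$$0\le\Lambda_{k+1}\le\Lambda_k-\Lambda_k'+C\sum_{(k+1)\text{-cells }\omega}\int\mathcal G(\omega).$$
Hence $\sum_{k\le n}\Lambda_k'\le C\|f\|_2^2$. Each tile of type (iii) contributes at least $\mu(I)$ to this sum. This proves (10).

**Step 2: one tree.** Let $T=I\times\omega\in\mathcal A_\sigma$ have level $k_0$, and choose $\xi\in\omega$. Put
$$Z_T=1_I\sup_N\Big|\sum_{k_0\le k<N}u_k^\xi\Big|,$$
where at each point $N$ is restricted so that $\omega_{k+1}(\xi)$ has size at most $2\sigma$ for all $k_0\le k<N$.

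The functions $d_k=\overline{\chi_\xi}u_k^\xi$ are martingale differences. Writing $V_k=V(\omega_k(\xi))$, we have
$$E_k|d_k|^2\le\rho(\omega_{k+1}(\xi))-z(\omega_k(\xi))\le V_{k+1}-V_k.$$
In the sums defining $Z_T$, we may replace $d_k$ by $d_k'=d_k1_{\{V_{k+1}\le8\sigma^2\}}1_{\{|d_k|\le2\sigma\}}$. The first cutoff is predictable, so
$$\sum_kE_k|d_k'|^2\le8\sigma^2,\qquad \sum_k|E_kd_k'|\le\frac{8\sigma^2}{2\sigma}.$$
Burkholder's inequality [B] bounds the fourth moment of the maximal function of a martingale with differences $h_k$ by
$$C\,\mathbb E\Big(\sum_kE_k|h_k|^2\Big)^2+C\sum_k\mathbb E|h_k|^4.$$
Apply it on $I$ to $h_k=d_k'-E_kd_k'$. We get $\|Z_T\|_4^4\le C\sigma^4\mu(I)$. By (10), the function $Z_\sigma=\max_{T\in\mathcal A_\sigma}Z_T$ satisfies $\|Z_\sigma\|_4^4\le C\sigma^2\|f\|_2^2$.

**Step 3: summation.** Fix $\alpha>0$. By (10), outside a set of measure $C\alpha^{-2}\|f\|_2^2$, all tiles over $x$ have size at most $\alpha$. Fix such an $x$ and a frequency $\lambda$. Let $s_k$ be the largest size of a tile over $x$ of level at most $k+1$ whose cell lies in $\omega_{k+1}(\lambda)$. Then $s_k$ is nondecreasing and $|u_k^\lambda(x)|\le s_k$.

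For $\sigma=2^{-m}\alpha$, $m\ge1$, the indices with $\sigma<s_k\le2\sigma$ form an interval. If it is nonempty, let $k_1$ be its first element. Some $T\in\mathcal A_\sigma$ over $x$, of level at most $k_1+1$, has its chosen frequency $\xi$ in $\omega_{k_1+1}(\lambda)$. Thus $u_k^\lambda=u_k^\xi$ for $k>k_1$, and the sum over the interval has modulus at most $2\sigma+2Z_\sigma(x)$. Consequently
$$S^*f(x)\le2\alpha+2\sum_{m\ge1}Z_{2^{-m}\alpha}(x).$$
By Step 2, the last sum has $L^4$ norm at most $C(\alpha\|f\|_2)^{1/2}$. Chebyshev's inequality proves (a).

**Proof of (b).** For a factor pair, put $y_j=Q_j\sum_{i\ge j}b_i/Q_{i+1}\in[0,1]$. Identify $b_j/q_j$ with an element of $\mathbb Z_{p_j}$. Then
$$e_\gamma(x)=\chi_\gamma(b)\prod_je\Big(\frac{l_j}{p_j}\cdot\frac{y_{j+1}}{q_j}\Big).$$
For a finite exponential sum $f$, expand each factor in its power series. This bounds $S^*f$ by a positive combination of Vilenkin maximal functions, with total weight at most $\exp(2\pi\sum_j1/q_j)$. They are formed with the coefficients $\hat f(\gamma)\prod_j(l_j/p_j)^{r_j}$, whose $\ell^2$ norms are at most $\|f\|_2$. Since $L^{2,\infty}$ is normable, (a) gives the weak type estimate. Convergence follows by density, as $\Gamma$ is a spectrum; completeness is reproved in the next section. ∎

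## 6. Proof of Theorem 3

We work on the infinite digit space. Write $x_{<k}=x-y_k/Q_k$ and $\Pi_k=S_{Q_k}$.

**Step 1.** For $j\le k$, with absolute constants $C$ and $\vartheta<1$,
$$\|(1-\Pi_k)E_j\|+\|(1-E_k)\Pi_j\|\le C\vartheta^{k-j}.\tag{13}$$
If $g=\Pi_jg$, then $\|g^{(r)}\|_2\le(2\pi Q_j)^r\|g\|_2$. Expanding $g(x_{<k})$ about $x$ bounds the second term by $C2^{j-k}$.

Now let $g=E_jg$. For $k\ge j$, expand $g=\sum_{\gamma<Q_k}g_{k,\gamma}e_\gamma(x_{<k})$. With $t=\gamma/Q_k\le1/2$, we have
$$g_{k+1,\gamma+lQ_k}=g_{k,\gamma}\,n_l(t),\qquad n_l(t)=\frac1{p_k}\sum_{b=0}^{p_k-1}e\Big(-\frac{(t+l)b}{p_k}\Big).$$
Here $\sum_l|n_l|^2=1$ and $|n_0|\ge\sin(\pi t)/(\pi t)$. Hence
$$1-|n_0|^2\le\min(\pi^2t^2/3,\,0.6)\le1.42\,t.$$
For $p_k\ge2$, it follows that
$$\sum_l|n_l(t)|^2\frac{t+l}{p_kq_k}\le\frac t4+\frac{1-|n_0|^2}2\le0.96\,t.$$
The final bound is trivial if $p_k=1$. By induction, $\sum_\gamma|g_{k,\gamma}|^2\gamma/Q_k\le0.96^{k-j}\|g\|_2^2$. Orthogonality in $x_{<k}$ gives
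$$\Big\|g-\sum_\gamma g_{k,\gamma}e_\gamma\Big\|_2^2\le4\pi^2\sum_\gamma|g_{k,\gamma}|^2(\gamma/Q_k)^2.$$
This proves (13). It also shows that the exponentials are complete.

**Step 2.** Let $f$ be a finite exponential sum, and put $f_k=(\Pi_{k+1}-\Pi_k)f$. Since $\Pi_k-E_k=(1-E_k)\Pi_k-E_k(1-\Pi_k)$, estimate (13) gives
$$\|(\Pi_k-E_k)f\|_2\le C\sum_i\vartheta^{|i-k|}\|f_i\|_2.$$
Summing squares and using Doob's inequality, we get $\|\sup_k|\Pi_kf|\|_2\le C\|f\|_2$.

For $\alpha<Q_k$, write $e_{\alpha+lQ_k}(x)=e_\alpha(x_{<k})e(\alpha y_k/Q_k)e(ly_k)$, and expand the middle factor. Then
$$f_k=\sum_{r\ge0}\frac{(2\pi iy_k)^r}{r!}\sum_le(ly_k)h_{l,r}(x_{<k}),\qquad \sum_l\|h_{l,r}\|_2^2\le\|f_k\|_2^2.$$
Apply Lemma 8 in the $k$th digit, with all other digits fixed. This gives $\|\max_l|S_{lQ_k}f_k|\|_2\le C\|f_k\|_2$. Summing squares over $k$, we conclude that
$$\Big\|\sup_{N\in\mathbb M}|S_Nf|\Big\|_2\le C\|f\|_2,\qquad \mathbb M=\{lQ_k:k\ge0,\ 1\le l\le R_k\}.$$

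**Step 3.** For each $m\ge0$, choose $N_m\in\mathbb M\cap[2^m,2^{m+1})$. Let $\Omega_m$ be the part of the cone $|w|\le a\operatorname{Im}w$ where $2^{-m-1}<\operatorname{Im}w\le2^{-m}$. On the $2^{-m-2}$-neighbourhood of $\Omega_m$,
$$|e(\gamma w)-1_{\{\gamma<N_m\}}|\le C_a\min(2^{-m}\gamma,\,2^m/\gamma).$$
The mean value inequality for holomorphic functions of $w$ now gives
$$\sum_m\Big\|\sup_{w\in\Omega_m}|f(\cdot+w)-S_{N_m}f|\Big\|_2^2\le C_a\|f\|_2^2.$$
The region $\operatorname{Im}w>1$ is handled by Cauchy–Schwarz. Since $f(x+w)=\mathcal Jf(e(x+w))$, the maximal inequality follows from Step 2. Density extends it to $L^2(\mu)$ and gives the nontangential limits. ∎

## 7. Proof of Theorem 4

Let $(\mu,\Gamma_4)$ be the factor pair with $p_j=q_j=2$. We use the theorem of Olevskii and Ul'yanov [O]: for every complete orthonormal system in real $L^2[0,1]$, some series with square-summable coefficients diverges almost everywhere after a rearrangement.

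The measure $\mu$ is nonatomic and symmetric about $1/3$. Let $\mathcal R$ be the operator of reflection about that point. The unitary operator $\frac{1-i}2+\frac{1+i}2\mathcal R$ maps $e_\gamma(x-\frac13)$ to the sum of its real and imaginary parts. These real functions therefore form a complete orthonormal system, to which the theorem applies. It follows that some rearranged series $\sum c_\gamma e_\gamma$, with $c\in\ell^2(\Gamma_4)$, diverges $\mu$-almost everywhere.

Take finite segments of distant tails of this series and rescale them. For each $r\ge1$, this gives a finite ordered sum of norm at most $2^{-r}$ whose maximal partial sum exceeds $r$ outside a set of measure $2^{-r}$. Replace each of its frequencies $\gamma$ by $4^r+4^{r+1}\gamma$. Both properties persist, because $x\mapsto4x\bmod1$ preserves $\mu$.

Concatenating these sums gives a series $\sum_ic_ie_{\alpha_i}$, with $c\in\ell^2$, whose partial sums are unbounded almost everywhere. Each of the disjoint sets $4^r+4^{r+1}\Gamma_4$ contains only finitely many $\alpha_i$. We can therefore choose $n_i$ so that the sets $\alpha_i+4^{n_i}\Gamma_4$ are disjoint subsets of $\Gamma_4$.

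For every integer $m\ge0$, the set $m+\Gamma_4$ is a spectrum of $\mu$. So the closed span of the exponentials with frequencies in $\alpha_i+4^{n_i}(m+\Gamma_4)$ is
$$\{e_{\alpha_i}(x)\,u(4^{n_i}x\bmod1):u\in L^2(\mu)\},$$
which does not depend on $m$. Replacing each $\alpha_i+4^{n_i}\Gamma_4$ by $\alpha_i+4^{n_i}(m_i+\Gamma_4)$ thus produces a spectrum $\Gamma\subset\mathbb N_0$, for any choice of the $m_i\ge0$.

Put $m_0=0$ and $\rho_0=0$, and make the following choices recursively.

1. Choose $m_i>m_{i-1}$ with $\sum_{N\ge m_i}\rho_{i-1}^{2N}\le1$.
2. Choose a finite exponential sum $g_i$, with frequencies in $\alpha_i+4^{n_i}(m_i+\Gamma_4)$, such that $\|g_i-e_{\alpha_i}\|_2\le2^{-i}$.
3. With $h_i=\sum_{k\le i}c_kg_k$, choose $\rho_i\in(1-2^{-i},1)$ such that $|\mathcal Jh_i(\rho_ie(x))-h_i(x)|\le1$ for all $x$.

The $g_i$ are orthogonal, so $f=\sum_ic_ig_i$ lies in $L^2(\mu)$. Since $\sum_i|c_i||g_i-e_{\alpha_i}|<\infty$ almost everywhere, the sequence $h_i(x)$ is unbounded almost everywhere. The first and third choices, with Cauchy–Schwarz, give
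$$|\mathcal Jf(\rho_ie(x))-h_i(x)|\le1+\|f\|_2.$$
Hence $F=\mathcal Jf$ has the required property. ∎
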